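\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\Pis}{\mathcal P_\Theta}

\title{Rajchman Self-Affine Measures Via Flattening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which self-affine measures on $\R^d$ have Fourier transform tending to zero at infinity. A self-affine measure not carried by a hyperplane has this property if and only if its image under every Pisot factor of the system is absolutely continuous. We make no separation, conformality, commutativity or proximality assumption, and the maps need only contract on average. The main step is an endpoint form of Fourier flattening: if the Fourier transform does not decay, then the frequencies of size at most $T$ at which it is nearly extremal lie in $O(\log T)$ unit balls. This forces an orbit of the linear parts to grow linearly, and the Pisot factor is built from that orbit. We also obtain a Salem--Zygmund theorem for self-affine sets.
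\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Rajchman property and Pisot factors}
Let $\Phi=(f_i)_{i\in I}$ be a finite family of invertible affine maps $f_i(x)=A_ix+b_i$ of $\R^d$. For a word $w=i_1\cdots i_n$, put $f_w=f_{i_1}\circ\cdots\circ f_{i_n}$ and let $A_w$ be its linear part. We always assume that $\Phi$ is \emph{affinely irreducible}: no proper affine subspace is preserved by all the $f_i$. When the $A_i$ are contractions, each probability vector $p$ with positive entries determines a unique probability measure $\mu$ with
\begin{equation}\label{eq:stationary}
\mu=\sum_{i\in I}p_i\,(f_i)_*\mu,
\end{equation}
called a \emph{self-affine measure} of $\Phi$. A measure is \emph{Rajchman} if its Fourier transform tends to $0$ at infinity. We show that there is just one obstruction to this property.

Let $\Theta$ be a nonsingular $N\times N$ integer matrix with no eigenvalue of modulus $1$. Write $\R^N=E^u\oplus E^s$ for its expanding and contracting subspaces, and let $P$ be the projection onto $E^u$ along $E^s$. Since $|\det\Theta|\geq1$, we have $E^u\neq0$. Let $\Pis$ be the group of affine maps of $E^u$ of the form
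\[
y\mapsto\Theta^ky+P\beta,\qquad k\in\Z,\quad\beta\in\Q^N .
\]

\begin{definition}
A \emph{Pisot factor} of $\Phi$ is a surjective affine map $\pi:\R^d\to E^u$, for some $\Theta$ as above, such that the maps $\pi\circ f_w$ fall into finitely many classes under left composition by $\Pis$.
\end{definition}

\begin{thm}\label{thm:family}
Suppose that the $A_i$ are contractions. Then all self-affine measures of $\Phi$ are Rajchman if and only if $\Phi$ has no Pisot factor.
\end{thm}

We deduce Theorem~\ref{thm:family} from a criterion for each individual measure, which holds in greater generality. Say that $(\Phi,p)$ \emph{contracts on average} if the top Lyapunov exponent $\chi$ of the random product $A_{i_1}\cdots A_{i_n}$ is negative. Equation~\eqref{eq:stationary} then still has a unique solution.

\begin{thm}\label{thm:main}
Suppose that $(\Phi,p)$ contracts on average, and let $\mu$ be the solution of~\eqref{eq:stationary}. The following are equivalent.
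\begin{enumerate}
\item $\mu$ is Rajchman.
\item $\pi_*\mu$ is absolutely continuous for every Pisot factor $\pi$.
\item $\pi_*\mu$ has a bounded density for every Pisot factor $\pi$.
\end{enumerate}
\end{thm}

\begin{remark}
\begin{enumerate}
\item The standing hypotheses exclude only trivial cases. If $\Phi$ is affinely reducible, or if some $A_i$ is singular, then $\mu$ charges a hyperplane and is not Rajchman.

\item Dividing by a maximal proper $\Theta$-invariant rational subspace turns a Pisot factor into one whose matrix has irreducible characteristic polynomial. So in Theorem~\ref{thm:family} we may take $\Theta$ to be multiplication by an algebraic integer $\theta$ with no conjugate on the unit circle. Then $E^u$ is the product of the archimedean completions of $\Q(\theta)$ in which $|\theta|>1$, and $P$ is the diagonal embedding. If $\dim E^u=1$, then $\pm\theta$ is a Pisot number.

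\item Reducible matrices are needed in Theorem~\ref{thm:main}. Give the six maps $(x,y)\mapsto(\frac{x+a}2,\frac{y+b}3)$, $a\in\{0,1\}$, $b\in\{0,1,2\}$, unequal positive weights with uniform marginals. Both coordinate projections of $\mu$ are Lebesgue measure. The obstruction to decay is the identity map, with $\Theta=\mathrm{diag}(2,3)$.

\item The kernel of a Pisot factor need not be invariant. Take $f_1(x,y)=(x/3,y/9)$ and $f_2(x,y)=(1+y/3,x/3)$. The linear parts have no common invariant line, and the group they generate contains $\Z^2$. Yet $\pi(x,y)=x$ is a Pisot factor with two classes. The attractor has dimension less than $1$, so no self-affine measure of this system is Rajchman.
\end{enumerate}
\end{remark}

Pisot factors are easy to rule out in practice.

\begin{cor}\label{cor:tests}
Suppose that the $A_i$ are contractions. All self-affine measures of $\Phi$ are Rajchman in each of the following cases.
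\begin{enumerate}
\item For some nonempty word $w$, no eigenvalue of $A_w^{-1}$ is an algebraic integer.
\item For some nonempty words $u,w$, there is no relation $\lambda^m=(\lambda')^n$ with $m,n\geq1$, $\lambda$ an eigenvalue of $A_u$ and $\lambda'$ an eigenvalue of $A_w$.
\item No finite index subgroup of $\langle A_i:i\in I\rangle$ acts through a cyclic group on a nonzero quotient of $\R^d$.
\end{enumerate}
\end{cor}

\subsection{Logarithmic flattening}
Our starting point is an idea of Khalil~\cite{Kh}. He proved that a measure which does not concentrate near hyperplanes has polynomial Fourier decay outside a set of frequencies covered, up to size $T$, by $O(T^\e)$ unit balls. He then obtained exponential mixing by showing that the frequencies produced by the dynamics are too spread out to stay in so sparse a set.

We run this argument in reverse: if decay fails, the dynamics \emph{does} stay in the sparse set. To extract an exact algebraic structure from this, we need the sparse set to be as small as it can possibly be. Put
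\[
\sigma=\limsup_{|\xi|\to\infty}|\hat\mu(\xi)|.
\]

\begin{thm}\label{thm:flat}
Let $\mu$ be as in Theorem~\ref{thm:main} and suppose that $\sigma>0$. There is $\e>0$ such that, for all $T\geq2$, the set
\[
\{\xi:\ |\xi|\leq T,\ |\hat\mu(\xi)|\geq\sigma-\e\}
\]
can be covered by $O(\log T)$ balls of radius $1$.
\end{thm}

The order $\log T$ is optimal for every such $\mu$; see Lemma~\ref{lem:persist}. We prove Theorem~\ref{thm:flat} directly, and do not need the non-concentration hypothesis of~\cite{Kh}.

\subsection{A Salem--Zygmund theorem}
A compact set supporting a Rajchman probability measure is called a set of multiplicity in the restricted sense. The next result identifies these among self-affine sets of dimension less than $1$.

\begin{thm}\label{thm:sets}
Suppose that the $A_i$ are contractions, and let $K$ be the attractor of $\Phi$. If $\pi(K)$ is Lebesgue null for some Pisot factor $\pi$, then $K$ supports no Rajchman probability measure. In particular, when $\dim_HK<1$, the set $K$ supports such a measure if and only if $\Phi$ has no Pisot factor.
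\end{thm}

\subsection{Prior results}
By theorems of Erd\H os~\cite{Er} and Salem~\cite{Sa}, the symmetric Bernoulli convolution with parameter $\lambda$ fails to be Rajchman exactly when $1/\lambda$ is a Pisot number other than $2$. The corresponding theorem for Cantor sets is due to Salem and Zygmund; see~\cite{Sa}.

On the line, Li and Sahlsten~\cite{LS1} proved decay when two contraction ratios are multiplicatively independent. Br\'emont~\cite{Br} settled the remaining cases, and also showed that in the Pisot case the Rajchman property is equivalent to absolute continuity. See Varj\'u and Yu~\cite{VY} for another approach. Rapaport~\cite{Ra} characterized the systems of similarities of $\R^d$ that admit a non-Rajchman self-similar measure. His criterion involves an invariant subspace on which the linear parts generate a virtually cyclic group. The example in Remark 1.4(4) shows that it cannot extend to affine maps in that form.

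For affine maps, Li and Sahlsten~\cite{LS2} proved decay when the linear parts generate a proximal and totally irreducible group. The homogeneous case, where all the $A_i$ coincide, is the subject of recent work of Feng and Yi~\cite{FY}; see also Solomyak~\cite{So} for power decay with typical parameters. To our knowledge, no criterion was available for general linear parts. Baker, Khalil and Sahlsten~\cite{BKS} used flattening to obtain rates of decay for several classes of dynamically defined measures. Our results give no rate; see~\cite{BB} for self-similar measures with slow decay.

\subsection{Outline of the argument}
Section~\ref{sec:prelim} introduces the random walk $\xi\mapsto\xi A_i$ on frequencies, for which $|\hat\mu|$ is subharmonic. In Section~\ref{sec:flat} we show that nearly extremal frequencies repel one another, and that the walk stays nearly extremal until it becomes bounded. Theorem~\ref{thm:flat} follows by tracking the difference of two frequencies through all scales, in the spirit of the Erd\H os--Kahane argument~\cite{Ka}.

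Section~\ref{sec:growth} is the step that handles arbitrary linear parts. Theorem~\ref{thm:flat} gives a subspace of frequencies on which the matrices $A_w$ have linear growth. A subspace of this kind with maximal dimension has a finite orbit, and on it the system is governed by the powers of one matrix. In Section~\ref{sec:pisot}, a martingale estimate and Pisot's determinant argument show that this matrix and the translations are arithmetic.

Section~\ref{sec:ac} proves the converse by passing to a torus, as Br\'emont does on the line. It is independent of Sections~\ref{sec:flat}--\ref{sec:pisot}. The main results are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $(\Phi,p)$ contracts on average. Frequencies are row vectors, $e(t)=e^{2\pi it}$, and $\hat\mu(\xi)=\int e(\xi x)\,d\mu(x)$. Fix $\Lambda\geq2$ with $\|A_i^{\pm1}\|\leq\Lambda$ for all $i$. Implicit constants may depend on $(\Phi,p)$ and on objects that have already been fixed.

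\subsection{The walk on frequencies}
Let $\omega\in I^{\mathbb N}$ have law $p^{\mathbb N}$, let $\omega|t$ be its prefix of length $t$, and let $p_w$ be the probability of a word $w$. Almost surely $\|A_{\omega|t}\|\leq e^{t\chi/2}$ for all large $t$. In particular, there is a word $a$ with $\|A_a\|<1$. The limit $X=\lim_tf_{\omega|t}(0)$ exists and has law $\mu$. The affine hull of $\operatorname{supp}\mu$ is $\Phi$-invariant, so $\mu$ is not carried by a hyperplane.

For a frequency $\xi$, put $\xi_t=\xi A_{\omega|t}$. Then
\begin{equation}\label{eq:mart}
M_t=\E\big[e(\xi X)\,\big|\,\omega|t\big]=e\big(\xi f_{\omega|t}(0)\big)\,\hat\mu(\xi_t)
\end{equation}
is a martingale bounded by $1$.

\begin{lem}\label{lem:lessthanone}
We have $|\hat\mu(\xi)|<1$ for all $\xi\neq0$.
\end{lem}

\begin{proof}
The set $\{|\hat\mu|=1\}$ consists of those $\xi$ with $\xi(x-y)\in\Z$ for all $x,y\in\operatorname{supp}\mu$. It is a closed subgroup containing no line, so it is discrete. It is mapped into itself by the invertible contraction $A_a$, so it is trivial.
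\end{proof}

\subsection{Cyclic factors}\label{sec:cyclic}
A \emph{cyclic factor} consists of the following data:
\begin{itemize}
\item a nonzero vector space $V$ and a map $A\in\mathrm{GL}(V)$ of spectral radius less than $1$;
\item a finite set $J\ni0$ on which the letters act by permutations $j\mapsto j\cdot i$, transitively;
\item surjective affine maps $\pi_j:\R^d\to V$, for $j\in J$, such that
\end{itemize}
\begin{equation}\label{eq:cyclic}
\pi_j\circ f_i=g_{ij}\circ\pi_{j\cdot i},\qquad g_{ij}(y)=A^{k_{ij}}y+c_{ij},\quad k_{ij}\in\Z,\quad c_{ij}\in V.
\end{equation}
Composing these identities gives $\pi_0\circ f_w=g_w\circ\pi_{0\cdot w}$, where $g_w(y)=A^{k(w)}y+c(w)$. We call $w$ a \emph{loop} if $0\cdot w=0$. The pairs $(k_t,j_t)=(k(\omega|t),\,0\cdot(\omega|t))$ form a Markov chain on $\Z\times J$. The increments of $k_t$ are bounded by $D=\max|k_{ij}|$.

\begin{lem}\label{lem:transient}
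Almost surely $k_t\to+\infty$. The expected number of times $t$ with $k_t=m$ is bounded uniformly in $m$.
\end{lem}

\begin{proof}
The linear part of $\pi_0\circ f_{\omega|t}$ tends to $0$, and the $\pi_j$ are surjective. Hence $A^{k_t}\to0$, and so $k_t\to+\infty$. The same holds from any initial state, so every state is transient. The probability of returning to $(m,j)$ does not depend on $m$, and $J$ is finite.
\end{proof}

A Pisot factor $\pi$ gives a cyclic factor with $V=E^u$ and $A=\Theta^{-1}$. Let $J$ be the set of classes, and choose representatives $\pi_j=\pi\circ f_{w_j}$ with $\pi_0=\pi$. Each $f_i$ is invertible, so it acts injectively on $J$, hence by a permutation.

\section{Extremal Frequencies and Logarithmic Flattening}\label{sec:flat}

In Sections~\ref{sec:flat}--\ref{sec:pisot} we assume that $\sigma>0$. Put
\[
Z(\e)=\{\xi:\ |\xi|\geq1/\e,\ |\hat\mu(\xi)|\geq\sigma-\e\}.
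\]
A sequence of frequencies $(\zeta_n)$ is \emph{extremal} if $|\zeta_n|\to\infty$ and $|\hat\mu(\zeta_n)|\to\sigma$.

\subsection{Repulsion and persistence}
Part (2) of the next lemma is an instance of a phenomenon familiar from the theory of generalized characters of infinite convolutions~\cite{HMP}.

\begin{lem}\label{lem:extremal}
Let $(\zeta_n)$ be extremal.
\begin{enumerate}
\item The sequence $(\zeta_nA_w)$ is extremal for every word $w$.
\item $\hat\mu(\zeta_n+\eta)-\hat\mu(\zeta_n)\hat\mu(\eta)\to0$, uniformly for $\eta$ in bounded sets.
\item If $(\zeta_n')$ is also extremal and $\zeta'_n-\zeta_n$ is bounded, then $\zeta'_n-\zeta_n\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $m$. For $|w|=m$ put $z_{n,w}=e(\zeta_nf_w(0))\hat\mu(\zeta_nA_w)$. Then $\hat\mu(\zeta_n)=\sum_wp_wz_{n,w}$. Moreover $\limsup_n|z_{n,w}|\leq\sigma$, because $|\zeta_nA_w|\to\infty$. Strict convexity of the disc gives $z_{n,w}-\hat\mu(\zeta_n)\to0$, which proves (1).

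In the formula $\hat\mu(\zeta_n+\eta)=\E[e(\zeta_nX)e(\eta X)]$, replace $e(\eta X)$ by $e(\eta f_{\omega|m}(0))$. The error tends to $0$ as $m\to\infty$, uniformly in $n$ and in bounded $\eta$. The resulting expression is
\[
\sum_{|w|=m}p_wz_{n,w}\,e(\eta f_w(0))=\hat\mu(\zeta_n)\,\E\big[e(\eta f_{\omega|m}(0))\big]+o(1)\qquad(n\to\infty).
\]
Letting $n\to\infty$ and then $m\to\infty$ proves (2).

If $\eta$ is a limit point of $\zeta_n'-\zeta_n$, then (2) gives $\sigma=\sigma|\hat\mu(\eta)|$. So $\eta=0$ by Lemma~\ref{lem:lessthanone}.
\end{proof}

By part (3), there is $\e_0>0$ such that
\begin{equation}\label{eq:gap}
|\xi-\xi'|\notin[1,\Lambda]\qquad\text{for all }\xi,\xi'\in Z(\e_0).
\end{equation}
We call the set $\{\Lambda^k\leq|\xi|<\Lambda^{k+1}\}$ the $k$th \emph{shell}.

\begin{lem}\label{lem:persist}
Given $\e,\delta\in(0,1)$, there are $\e'>0$ and $R\geq1$ with the following property. Let $\xi\in Z(\e')$ with $|\xi|>R$, and let $\tau$ be the first time at which $|\xi_t|\leq R$. Then, with probability at least $1-\delta$, we have $\xi_t\in Z(\e)$ for all $t\leq\tau$.

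In particular, $Z(\e)$ meets the $k$th shell for every sufficiently large $k$.
\end{lem}

\begin{proof}
Put $\e'=\e\delta/2$. Choose $R\geq\Lambda/\e$ so that $|\hat\mu|\leq\sigma+\e'$ on $\{|\xi|\geq R/\Lambda\}$. The walk stays in this region up to time $\tau$. By~\eqref{eq:mart},
\[
\sigma+\e'-|M_{\min(t,\tau)}|
\]
is a nonnegative supermartingale, and its initial value is at most $2\e'$. By the maximal inequality, it stays below $\e$ with probability at least $1-\delta$. This proves the first assertion.

The set $Z(\e')$ is unbounded, and $\tau$ is almost surely finite. A walk started beyond a given shell cannot jump over it. This proves the second assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flat}}
Apply Lemma~\ref{lem:persist} with $\e=\e_0$ and $\delta=1/4$, and call the resulting constants $\e_1$ and $R$. It suffices to show that every $1$-separated subset $S$ of $Z(\e_1)\cap\{R<|\xi|\leq T\}$ has $O(\log T)$ elements.

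Run the walks from all points of $S$ with the \emph{same} $\omega$. Since $\chi<0$, there is a constant $C$ such that, with probability at least $3/4$, all the stopping times $\tau$ are at most $C\log T$. Call $\xi\in S$ good for $\omega$ if $\tau\leq C\log T$ and $\xi_t\in Z(\e_0)$ for all $t\leq\tau$. Each $\xi$ is good with probability at least $1/2$. So for some $\omega$, at least half the points of $S$ are good.

Let $\xi\neq\xi'$ be good for this $\omega$, with the same stopping time $\tau$. We have $|\xi_0-\xi_0'|\geq1$. If $t<\tau$ and $|\xi_t-\xi_t'|\geq1$, then this distance exceeds $\Lambda$ by~\eqref{eq:gap}, and hence $|\xi_{t+1}-\xi_{t+1}'|\geq1$. By induction $|\xi_\tau-\xi'_\tau|\geq1$.

Thus the good points with a given value of $\tau$ inject into a $1$-separated subset of the ball of radius $R$, and there are $O(1)$ of them. As $\tau\leq C\log T$, we get $\#S=O(\log T)$. \qed

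\section{Subspaces of Linear Growth}\label{sec:growth}

The aim of this section is the following statement. It allows a translation of the origin of $\R^d$, which affects neither $|\hat\mu|$ nor the notion of a Pisot factor.

\begin{prop}\label{prop:cyclic}
After translating the origin, there are a subspace $W$ of frequencies containing an extremal sequence, and a cyclic factor with the following properties.
\begin{enumerate}
\item $V=\R^d/W^\perp$, and $\pi_0$ is the quotient map.
\item Each $\pi_j$ has the form $\pi_0\circ f_{w_j}$ for a word $w_j$.
\item There is a loop $a$ with $\|A_a\|<1$ and $g_a=A$.
\end{enumerate}
\end{prop}

Call a subspace $W$ of frequencies \emph{thin} if
\[
\#\{A_w|_W:|w|\leq s\}=O(s)\qquad(s\geq1).
\]
Here $A_w|_W$ is the map $\eta\mapsto\eta A_w$ restricted to $W$. For an equivalence relation $\sim$ on words, put
\[
W(\sim)=\{\eta:\ \eta A_w=\eta A_{w'}\text{ whenever }w\sim w'\}.
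\]
This subspace is cut out by finitely many of its defining equations. It is thin if the words of length at most $s$ lie in $O(s)$ classes.

\subsection{Existence of a thin subspace}

\begin{lem}\label{lem:thin}
Some thin subspace contains an extremal sequence.
\end{lem}

\begin{proof}
Let $\e_1$ be as in the proof of Theorem~\ref{thm:flat}. For $k\geq0$, let $n_k$ be the largest size of a $1$-separated subset of $Z(\e_1)$ in the $k$th shell. Theorem~\ref{thm:flat} gives $\sum_{k\leq K}n_k=O(K)$. Apply the Hardy--Littlewood maximal inequality to $(n_k)_{0\leq k\leq2K}$. It gives a constant $C$ such that, for every large $K$, some $k\in[K/2,K]$ satisfies
\begin{equation}\label{eq:goodshell}
\sum_{|l-k|\leq s}n_l\leq Cs\qquad\text{for all }1\leq s\leq k.
\end{equation}
By the last assertion of Lemma~\ref{lem:persist}, there is an extremal sequence $(\zeta_n)$ whose terms lie in shells satisfying~\eqref{eq:goodshell}.

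By Lemma~\ref{lem:extremal}(1),(3) and a diagonal argument, we may assume that for each pair of words the sequence $\zeta_n(A_w-A_{w'})$ tends either to $0$ or to infinity. Write $w\sim w'$ in the first case.

Fix $s$. For large $n$, inequivalent words of length at most $s$ give $1$-separated points $\zeta_nA_w$ of $Z(\e_1)$. Their shell indices are within $s$ of that of $\zeta_n$. By~\eqref{eq:goodshell} there are at most $Cs$ classes of such words, so $W(\sim)$ is thin.

The finitely many equations that define $W(\sim)$ hold for $\zeta_n$ up to $o(1)$. Hence $\operatorname{dist}(\zeta_n,W(\sim))\to0$. Since $\hat\mu$ is uniformly continuous, the orthogonal projections of the $\zeta_n$ to $W(\sim)$ form an extremal sequence.
\end{proof}

\subsection{Finiteness of the orbit}
Among the thin subspaces containing an extremal sequence, fix one of maximal dimension and call it $W$. Put $\mathcal O=\{A_w|_W:w\text{ a word}\}$. Fix a word $a$ with $\|A_a\|<1$.

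\begin{lem}\label{lem:uniform}
There is $C$ such that $\#\{A_w|_{WA_u}:|w|\leq s\}\leq Cs$ for all words $u$ and all $s\geq1$.
\end{lem}

\begin{proof}
Consider the chains $\{\eta\mapsto\eta A_uA_a^n:n\in\Z\}$ of maps defined on $W$. Any two are equal or disjoint, and together they cover $\mathcal O$. Suppose that $u_1,\dots,u_m$ give distinct chains. The words $u_la^n$ with $1\leq l\leq m$ and $1\leq n\leq s$ then give $ms$ distinct elements of $\mathcal O$. Their lengths are at most $s|a|+\max|u_l|$. Letting $s\to\infty$ and using that $W$ is thin, we see that $m$ is bounded. So there are finitely many chains.

Along a chain, the operator norm decreases by a factor of at least $\|A_a\|^{-1}$ at each step. Hence each interval $[\Lambda^k,\Lambda^{k+1})$, $k\in\Z$, contains the norms of only $O(1)$ elements of $\mathcal O$. For $|w|\leq s$, the norm of $A_{uw}|_W$ is within a factor $\Lambda^s$ of that of $A_u|_W$. So there are $O(s)$ such maps, uniformly in $u$. They correspond bijectively to the maps $A_w|_{WA_u}$.
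\end{proof}

\begin{lem}\label{lem:finite}
There are only finitely many subspaces of the form $WA_u$.
\end{lem}

\begin{proof}
Suppose that the subspaces $W_n=WA_{u_n}$ are pairwise distinct. After passing to a subsequence, for each pair $w,w'$ the statement ``$A_w=A_{w'}$ on $W_n$'' is either true for all large $n$ or false for all large $n$. Write $w\sim w'$ in the first case. By Lemma~\ref{lem:uniform}, the subspace $W(\sim)$ is thin.

Since $W(\sim)$ is defined by finitely many equations, it contains $W_n$ for all large $n$. By Lemma~\ref{lem:extremal}(1), it therefore contains an extremal sequence. It also contains two distinct subspaces of dimension $\dim W$. This contradicts the maximality of $\dim W$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cyclic}}
The matrix $A_a$ permutes the finite set of Lemma~\ref{lem:finite}. After replacing $a$ by a power, we may assume that $WA_a=W$. Move the origin to the fixed point of $f_a$. Let $\pi_0$ be the quotient map onto $V=\R^d/W^\perp$, so that $V^*=W$. Let $A$ be the contraction induced by $A_a$ on $V$. Then $\pi_0\circ f_a=A\circ\pi_0$.

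By duality, the linear maps $\pi_0A_w$ correspond bijectively to the elements of $\mathcal O$. Let $J$ be the set of their classes under left multiplication by $\{A^k:k\in\Z\}$, and let $0$ be the class of $\pi_0$.

If $u_1,\dots,u_m$ give distinct classes, then the words $a^nu_l$ with $1\leq l\leq m$ and $1\leq n\leq s$ give $ms$ distinct elements of $\mathcal O$. As in Lemma~\ref{lem:uniform}, thinness bounds $m$. So $J$ is finite.

Right multiplication by $A_i$ is injective on $J$, so it is a permutation. Every class is reached from $0$, so the action is transitive. Choose words $w_j$ with $0\cdot w_j=j$, with $w_0$ empty, and put $\pi_j=\pi_0\circ f_{w_j}$. The linear parts of $\pi_j\circ f_i$ and $\pi_{j\cdot i}$ differ by a power of $A$. This is~\eqref{eq:cyclic}. \qed

\section{Construction of the Pisot Factor}\label{sec:pisot}

In this section we prove the following.

\begin{prop}\label{prop:factor}
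If $\sigma>0$, there is a Pisot factor $\pi$ such that $\pi_*\mu$ is not Rajchman.
\end{prop}

Fix the data of Proposition~\ref{prop:cyclic} and put $\nu=(\pi_0)_*\mu$. Then $\hat\nu=\hat\mu$ on $W$. The loop $a$ has $k(a)=1$ and $c(a)=0$. We write $\|x\|_\Z$ for the distance from $x\in\R$ to $\Z$.

\subsection{A square summability estimate}

\begin{lem}\label{lem:visit}
There are $p_*\in(0,1)$ and $L$ with the following property. For every $n\geq0$, with probability at least $p_*$, the chain $(k_t,j_t)$ visits $(n,0)$ before $k_t$ exceeds $n+L$.
\end{lem}

\begin{proof}
Put $L_0=(\#J+1)D$. If $n\leq L_0$, the word $a^n$ leads to $(n,0)$. Otherwise, wait for the first time at which $k_t\geq n-L_0$. This time is finite by Lemma~\ref{lem:transient}, and then $k_t\leq n-L_0+D$. A word of length at most $\#J$ now leads to a state $(n',0)$ with $n-2L_0\leq n'\leq n$. After that, $a^{n-n'}$ leads to $(n,0)$. This continuation has bounded length, so the lemma follows from the strong Markov property.
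\end{proof}

\begin{lem}\label{lem:ray}
There is a nonzero $\eta\in W$ such that $|\hat\nu(\eta A^{-n})|\geq\sigma/2$ for all $n\geq0$, and
\begin{equation}\label{eq:l2}
\sum_{n\geq0}\|\eta A^{-n}c(u)\|_\Z^2<\infty\qquad\text{for every loop }u.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: the lower bound.} Let $\e'$ and $R$ be given by Lemma~\ref{lem:persist} with $\e=\sigma/2$ and $\delta=p_*/2$. Start the walk at $\zeta\in W\cap Z(\e')$. Its position $\zeta A_{\omega|t}$ is the composition of $\zeta A^{k_t}$ with the linear part of $\pi_{j_t}$. So its norm is comparable to $|\zeta A^{k_t}|$, and it equals $\zeta A^n$ when the chain is at $(n,0)$.

The norm $|\zeta A^k|$ decreases with $k$. Hence there is $R'$ such that, if $|\zeta A^n|\geq R'$, then on the event of Lemma~\ref{lem:visit} the walk reaches $\zeta A^n$ before time $\tau$. That event meets the event of Lemma~\ref{lem:persist}. Therefore
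\[
|\hat\nu(\zeta A^n)|\geq\sigma/2\qquad\text{whenever }n\geq0\text{ and }|\zeta A^n|\geq R'.
\]
Take an extremal sequence $(\zeta_m)$ in $W$, and let $N_m$ be the largest $n$ with $|\zeta_mA^n|\geq R'$. Then $N_m\to\infty$. Along a subsequence, $\zeta_mA^{N_m}$ converges to some $\eta\neq0$. By continuity, $|\hat\nu(\eta A^{-n})|\geq\sigma/2$ for all $n\geq0$.

\emph{Step 2: the martingale increments.} For $\zeta\in W$ and a nonempty loop $u$, put
\[
\Delta_u(\zeta)=\big|e(\zeta c(u))\,\hat\nu(\zeta A^{k(u)})-\hat\nu(\zeta)\big|^2.
\]
Consider the martingale~\eqref{eq:mart} started at $\zeta$. If the chain is at $(n,0)$ at time $t$ and the next letters spell $u$, then $|M_{t+|u|}-M_t|^2=\Delta_u(\zeta A^n)$. Orthogonality of martingale increments gives $\sum_t\E|M_{t+|u|}-M_t|^2\leq|u|$. By Lemma~\ref{lem:visit},
\[
p_*\,p_u\sum_{n\geq0}\Delta_u(\zeta A^n)\leq|u|.
\]
Apply this to $\zeta_m$ and let $m\to\infty$. Fatou's lemma yields
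\begin{equation}\label{eq:delta}
\sum_{n\geq0}\Delta_u(\eta A^{-n})<\infty.
\end{equation}

\emph{Step 3: the phases.} Put $F_n=\hat\nu(\eta A^{-n})$. For $u=a$, estimate~\eqref{eq:delta} says that $(F_{n-1}-F_n)_{n\geq0}$ is square summable. Hence so is $(F_{n-k}-F_n)_{n\geq0}$, for every fixed $k\in\Z$. For a general loop $u$, estimate~\eqref{eq:delta} now shows that
\[
\big(e(\eta A^{-n}c(u))-1\big)F_n
\]
is square summable. Since $|F_n|\geq\sigma/2$, this is~\eqref{eq:l2}.
\end{proof}

\subsection{Pisot's lemma}
Let $S$ be the shift on two-sided sequences, $(Sx)_n=x_{n+1}$. A sequence annihilated by a nonzero polynomial in $S$ is a finite sum of terms $q_\theta(n)\theta^n$, with $q_\theta$ a nonzero polynomial and $\theta\neq0$. We call these $\theta$ its \emph{roots}. Its \emph{expanding part} is the sum of the terms with $|\theta|>1$.

The next lemma is essentially due to Pisot~\cite{Pi}, and we recall the proof. It uses two classical facts from~\cite[Chapter I]{Sa}.
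\begin{itemize}
\item \emph{Kronecker's criterion.} The series $\sum a_nz^n$ is rational if $\det(a_{i+j})_{0\leq i,j\leq n}=0$ for all large $n$.
\item \emph{Fatou's theorem.} A rational power series with integer coefficients is a quotient of integer polynomials whose denominator has constant term $1$.
\end{itemize}

\begin{lem}\label{lem:pisot}
Let $x$ be a real linear recurrence sequence whose roots all have modulus greater than $1$, and suppose that $\sum_{n\geq0}\|x_n\|_\Z^2<\infty$. Then $x$ is the expanding part of a rational sequence $r$ with $Q(S)r=0$. Here $Q\in\Z[z]$ is monic, $Q(0)\neq0$, and $Q$ has no zero on the unit circle.
\end{lem}

\begin{proof}
Let $a_n$ be an integer nearest to $x_n$. Write the recurrence as $\sum_{l=0}^mq_lx_{n+l}=0$ with $q_m=1$. The sequence $\delta_n=\sum_lq_la_{n+l}$, $n\geq0$, is square summable. Put $\rho_j=(\sum_{i\geq j}\delta_i^2)^{1/2}$, so that $\rho_j\to0$.

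In the matrix $(a_{i+j})_{0\leq i,j\leq n}$, column operations replace the $j$th column by $(\delta_{i+j-m})_i$ for every $j\geq m$. The first $m$ columns have norm at most $C^n$, for some constant $C$. By Hadamard's inequality, the determinant is at most $C^{mn}\rho_0\cdots\rho_{n-m}$ in absolute value. This tends to $0$, and the determinant is an integer, so it vanishes for large $n$.

By the results of Kronecker and Fatou, $a_n$ satisfies a monic integer recurrence for large $n$. We may take its constant term to be nonzero. Let $r$ be the two-sided solution that agrees with $a_n$ for large $n$. It is rational, and by Gauss's lemma its minimal polynomial $Q$ is monic with integer coefficients.

Since $r_n-x_n\to0$ as $n\to+\infty$, all roots of $r-x$ have modulus less than $1$. Hence $x$ is the expanding part of $r$, and $r$ has no root on the unit circle.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:factor}}
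Let $\eta$ be as in Lemma~\ref{lem:ray}. Define a linear map from $V$ to real sequences by
\[
\iota(y)=(\eta A^{-n}y)_{n\in\Z}.
\]
Its image $V'$ is nonzero, and $\iota A^{-1}=S\iota$. The maps $g_{ij}$ and $g_w$ descend to $V'$, and we keep the same notation for them there. For a loop $u$, the map $g_u$ becomes $y\mapsto S^{-k(u)}y+x^u$, where $x^u=\iota(c(u))$.

For each $j\in J$ choose a word $v_j$ with $j\cdot v_j=0$. Let $\mathcal U$ be the finite set of loops $w_jv_j$ and $w_j\,i\,v_{j\cdot i}$. Since $\pi_j=\pi_0\circ f_{w_j}$, we have
\begin{equation}\label{eq:generators}
g_{ij}=g_u\circ g_{u'}^{-1},\qquad\text{where }u=w_j\,i\,v_{j\cdot i},\quad u'=w_{j\cdot i}\,v_{j\cdot i}.
\end{equation}

For $u\in\mathcal U$, Lemmas~\ref{lem:ray} and~\ref{lem:pisot} give a rational sequence $r^u$ with expanding part $x^u$. Let $U$ be the rational span of all shifts of these sequences. It is finite dimensional, and $S$ is invertible on it. The group generated by the $S^mr^u$, with $m\geq0$ and $u\in\mathcal U$, is finitely generated because the recurrences are monic and integral. It is therefore an $S$-stable lattice in $U$.

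In a basis of this lattice, $S$ is a nonsingular integer matrix $\Theta$ with no eigenvalue of modulus $1$. We regard $U\otimes\R$ as a space of real sequences. The projection $P$ takes the expanding part. Thus $E^u$ is the real span of the shifts of the $x^u$, and $E^u\subseteq V'$.

We claim that $E^u=V'$. By~\eqref{eq:generators}, all the $g_w$ have translation part in $E^u$. Since $k_t\to\infty$,
\[
\iota\pi_0(X)=\lim_{t\to\infty}g_{\omega|t}\big(\iota\pi_{j_t}(0)\big)\in E^u
\]
almost surely. The map $\iota\pi_0:\R^d\to V'$ is onto, and $\mu$ is not carried by a hyperplane. This proves the claim.

Put $\pi=\iota\pi_0$. For $u\in\mathcal U$ we have $x^u=Pr^u$, so $g_u\in\Pis$. By~\eqref{eq:generators}, every $g_{ij}$ lies in $\Pis$. Hence each $\pi\circ f_w$ is $\Pis$-equivalent to one of the finitely many maps $\iota\pi_j$, and $\pi$ is a Pisot factor.

Finally, at the frequency $y\mapsto y_n$ on $V'$, the Fourier transform of $\pi_*\mu$ equals $\hat\nu(\eta A^{-n})$. These frequencies tend to infinity with $n$, and the values have modulus at least $\sigma/2$. So $\pi_*\mu$ is not Rajchman. \qed

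\section{Absolute Continuity of Pisot Factors}\label{sec:ac}

Let $\pi$ be a Pisot factor. Form the associated cyclic factor as in Section~\ref{sec:cyclic}, with $g_{ij}(y)=\Theta^{-k_{ij}}y+P\beta_{ij}$. Put $\nu_j=(\pi_j)_*\mu$.

\begin{prop}\label{prop:ac}
If $\nu_0$ is Rajchman, then it has a bounded density.
\end{prop}

Choose an integer $q\geq1$ such that the lattice $\mathcal L=q^{-1}\Z^N$ contains all the $\beta_{ij}$. Then $\Theta\mathcal L\subseteq\mathcal L$. Let $\mathbb T=\R^N/\mathcal L$.

\subsection{Passing to the torus}

\begin{lem}\label{lem:haar}
If $\nu$ is a Rajchman probability measure on $E^u$, then the images of $\Theta^n_*\nu$ in $\mathbb T$ converge weakly to Haar measure as $n\to\infty$.
\end{lem}

\begin{proof}
A nontrivial character of $\mathbb T$ is given by a nonzero integer row vector $m$. The corresponding Fourier coefficient is the value of $\hat\nu$ at $m\Theta^n|_{E^u}$. So it suffices to show that $m|_{E^u}\neq0$. Otherwise, the vectors $m\Theta^n$ would span a nonzero invariant rational subspace on which all eigenvalues of $\Theta$ have modulus less than $1$. But the determinant of $\Theta$ on such a subspace is a nonzero integer.
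\end{proof}

Fix $n\geq0$. Let $\tau$ now denote the first time at which $k_t>n$, so that $k_\tau-n\in\{1,\dots,D\}$. Let $\beta_s$ be the vector $\beta_{ij}$ used in the step from time $s$ to time $s+1$, and put
\[
\lambda_n=\sum_{s<\tau}\Theta^{n-k_s}\beta_s.
\]
All exponents here are nonnegative, so $\lambda_n\in\mathcal L$. Write $X=f_{\omega|\tau}(X')$. Then $X'$ has law $\mu$ and is independent of $\omega|\tau$. Iterating~\eqref{eq:cyclic} gives
\[
\Theta^n\pi(X)=\Theta^{n-k_\tau}\pi_{j_\tau}(X')+P\lambda_n.
\]
Put $Y_n=P\lambda_n-\lambda_n\in E^s$. We obtain
\begin{equation}\label{eq:torus}
\Theta^n\pi(X)\equiv\Theta^{n-k_\tau}\pi_{j_\tau}(X')+Y_n\pmod{\mathcal L}.
\end{equation}
Since $\Theta$ contracts $E^s$, there are constants $C$ and $\kappa\in(0,1)$ such that
\begin{equation}\label{eq:stable}
|Y_n|\leq C\sum_{m\leq n}\kappa^{n-m}\,\#\{s:k_s=m\}.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:ac}}
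Condition on the pair $(k_\tau-n,j_\tau)=(r,j)$. By~\eqref{eq:torus}, the image of $\Theta^n_*\nu_0$ in $\mathbb T$ is the image of
\[
\sum_{r=1}^D\sum_{j\in J}(\Theta^{-r}_*\nu_j)\otimes\rho_{n,r,j},
\]
where the $\rho_{n,r,j}$ are measures on $E^s$ whose sum is the law of $Y_n$. By~\eqref{eq:stable} and Lemma~\ref{lem:transient}, $\E|Y_n|$ is bounded. So along a subsequence these measures converge weakly, and one of the limits $\rho=\rho_{r,j}$ is nonzero.

By Lemma~\ref{lem:haar}, the image of $(\Theta^{-r}_*\nu_j)\otimes\rho$ in $\mathbb T$ is dominated by Haar measure. Hence this product is dominated by a multiple of Lebesgue measure on $\R^N$. Evaluate it on sets $B\times B'$, where $B'\subseteq E^s$ is a fixed bounded set with $\rho(B')>0$. It follows that $\nu_j$ has a bounded density.

Finally, choose a word $v$ with $j\cdot v=0$. By~\eqref{eq:stationary} and~\eqref{eq:cyclic}, we have $\nu_j\geq p_v\,g_*\nu_0$ for an invertible affine map $g$. So $\nu_0$ has a bounded density too. \qed

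\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}
The image of a Rajchman measure under a surjective affine map is Rajchman. So (1) implies (3) by Proposition~\ref{prop:ac}. Clearly (3) implies (2). If (1) fails, Proposition~\ref{prop:factor} gives a Pisot factor $\pi$ for which $\pi_*\mu$ is not Rajchman. By the Riemann--Lebesgue lemma, $\pi_*\mu$ is not absolutely continuous, so (2) fails. \qed

\subsection{Proof of Theorem~\ref{thm:family}}
If there is no Pisot factor, condition (2) of Theorem~\ref{thm:main} is vacuous for every $p$.

Conversely, let $\pi$ be a Pisot factor and put $\varrho=\max\|A_i\|<1$. Choose a positive probability vector $p$ with entropy $H(p)<\log(1/\varrho)$. Covering by cylinders of typical words shows that $\mu$ is carried by a set of Hausdorff dimension at most $H(p)/\log(1/\varrho)<1$. Hence $\pi_*\mu$ is singular, and $\mu$ is not Rajchman. \qed

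\subsection{Proof of Corollary~\ref{cor:tests}}
Suppose that $\pi$ is a Pisot factor, and let $\pi'$ be its linear part. The group generated by the $f_i$ acts on the finite set $J$, and the stabilizer of $0$ has finite index. The linear part $B$ of an element of this stabilizer satisfies $\pi'B=\Theta^{-k}\pi'$ for some $k\in\Z$. This contradicts (3).

Fix an eigenvalue $\theta$ of $\Theta$ on $E^u$. For a nonempty word $w$, some power $w^m$ is a loop, and $k(w^m)\geq1$ because $A_w$ is a contraction. So $A_w$ has an eigenvalue $\lambda$ with $\lambda^{-m}=\theta^{k(w^m)}$. This contradicts both (1) and (2). In each case there is no Pisot factor, and Theorem~\ref{thm:family} applies. \qed

\subsection{Proof of Theorem~\ref{thm:sets}}
Suppose that $\pi(K)$ is null. Each $\pi_j(K)=\pi(f_{w_j}K)$ is contained in $\pi(K)$, so it is null as well.

The $A_i$ are contractions, so there is $m$ such that every word of length at least $m$, read from any state, increases $k$ by at least $1$. Hence, for \emph{every} $\omega$, each value of $k_s$ is taken at most $m$ times. By~\eqref{eq:stable}, all the $Y_n$ lie in a fixed closed ball $B'\subseteq E^s$.

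The identity~\eqref{eq:torus} holds for every $\omega$. It shows that, for all $n$, the image of $\Theta^n\pi(K)$ in $\mathbb T$ lies in the image of
\[
\bigcup_{r=1}^D\bigcup_{j\in J}\big(\Theta^{-r}\pi_j(K)+B'\big).
\]
This image is a compact set of Haar measure zero. By Lemma~\ref{lem:haar}, the set $\pi(K)$ supports no Rajchman probability measure, and hence neither does $K$.

If $\dim_HK<1$, then $\pi(K)$ is null for every Pisot factor $\pi$. If there is no Pisot factor, then $K$ supports Rajchman measures by Theorem~\ref{thm:family}. \qed

\end{document}
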